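\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newcommand{\MM}{\mathcal M}
\newcommand{\RE}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\ddc}{dd^c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSH}{PSH}

\title[Existence of cscK metrics of Poincar\'e type]
{Existence of constant scalar curvature K\"ahler metrics of Poincar\'e type}
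\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a smooth connected divisor in a compact K\"ahler manifold $X$.
We prove that a K\"ahler class contains a constant scalar curvature metric of Poincar\'e type on $X\setminus D$ if the Mabuchi functionals of the pair $(X,D)$ and of $D$ are coercive.
In the absence of holomorphic vector fields, the converse also holds.
This proves, in that case, the analytic form of Sz\'ekelyhidi's conjecture on complete canonical metrics.
The estimates in the cusp come from envelopes which remove the end of the manifold, and from convexity of the Mabuchi functional along weak geodesics which push the end to infinity.
As an application, the complement of any smooth hypersurface of large degree in a polarized manifold carries such a metric in the class of the polarization.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
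\tableofcontents

\section{Introduction}

Let $(X,\omega_0)$ be a connected compact K\"ahler manifold of complex dimension $n\geq2$, let $\alpha=[\omega_0]$, and let $D$ be a smooth connected divisor.
We use $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $S_\omega=\tr_\omega\Ric(\omega)$.
Fix a defining section $s_D$ and a Hermitian metric on $\mathcal O(D)$, with curvature $\Theta$, such that
\[
 t=-\log|s_D|^2\geq1,\qquad \ddc t=\Theta-[D].
\]
A K\"ahler metric $\omega_\varphi=\omega_0+\ddc\varphi$ on $X\setminus D$ is of \textit{Poincar\'e type} in the class $\alpha$ if it is uniformly equivalent to $\omega_0+t^{-2}dt\wedge d^ct$, if $\varphi=O(1+\log t)$, and if $d\varphi$ is bounded with all its derivatives \cite{AuSpace}.
Such a metric is complete and has finite volume.
We write
\[
 \overline S=n\frac{(c_1(X)-[D])\cdot\alpha^{n-1}}{\alpha^n},\qquad
 \overline S_D=(n-1)\frac{c_1(D)\cdot\alpha|_D^{n-2}}{\alpha|_D^{n-1}},\qquad
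 \sigma=\overline S_D-\overline S .
\]
The first number is the average scalar curvature of any metric of Poincar\'e type in $\alpha$.
We ask when $\alpha$ contains one with constant scalar curvature, that is, a cscK metric of Poincar\'e type.

\subsection{Existence in the compact case}
Berman--Berndtsson \cite{BB} proved that the Mabuchi functional of a compact K\"ahler manifold is convex along weak geodesics.
Berman--Darvas--Lu \cite{BDL17,BDL20} deduced that a cscK metric forces the functional to be coercive modulo automorphisms, and Chen--Cheng \cite{CC1,CC2} proved the converse.
Zheng \cite{Zheng} extended this equivalence to metrics with a fixed positive cone angle along $D$.
Metrics of Poincar\'e type correspond to cone angle zero.

\subsection{Earlier results for metrics of Poincar\'e type}
When $K_X+D$ is ample, Kobayashi \cite{Kob} and Tian--Yau \cite{TY} constructed K\"ahler--Einstein metrics of Poincar\'e type.
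Guenancia \cite{Gue} obtained them as limits of cone metrics.
Following Donaldson's work on toric varieties \cite{Don}, Sz\'ekelyhidi \cite{Sze} conjectured that existence in a general class is governed by the stability of $(X,D,\alpha)$.
Auvray \cite{AuTop,AuAsym} found two necessary conditions: $\sigma>0$, and $D$ carries a cscK metric in $\alpha|_D$.
Apostolov--Auvray--Sektnan \cite{AAS} added the stability of $D$ to the conjecture and verified the resulting statement on Hirzebruch surfaces.

Sektnan \cite{Sek} developed the linear theory and a blow-up construction, and Xu--Zheng \cite{XuZheng} proved uniqueness.
Aoi \cite{Aoi} approximated a given cscK metric of Poincar\'e type by cone metrics, under further hypotheses.
Xiao \cite{Xiao} showed that coercivity at angle zero yields cscK metrics with small positive cone angles.
To our knowledge, no general existence criterion was known at angle zero.

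\subsection{The difficulties caused by the cusp}
The estimates of Chen--Cheng start from a bound for the entropy.
In our setting the region $\{t\geq T\}$ has volume of order $T^{-1}$.
A global bound therefore allows the entropy per unit volume there to be of order $T$, whereas we need it to be bounded.
We must also prevent the metrics induced on the nearby copies of $D$ from drifting to infinity in the space of K\"ahler metrics.
The number of dyadic scales in the cusp is infinite, so the estimate that excludes this drift must have a sharp constant.

Our approach adapts an idea from Yao's proof of uniqueness for scalar-flat ALE metrics \cite{Yao}.
There, envelopes and the description of their Monge--Amp\`ere measures on contact sets separate the end from the compact part.
Convexity along weak geodesics then controls the entropy carried by the end.
We use this combination to obtain a priori estimates.
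The degeneration of weak geodesics on open sets, which is an obstacle in \cite{Yao}, supplies our sharp constant.

\subsection{Main Theorems}
Fix a smooth volume form $dV$ on $X$ and put $\theta=\Ric(dV)-\Theta$.
With $E$ denoting the Monge--Amp\`ere energy, the Mabuchi functional of the pair is
\[
 \MM(\varphi)=\int_X\log\frac{\omega_\varphi^n}{e^tdV}\,\omega_\varphi^n
 -\sum_{j=0}^{n-1}\int_X\varphi\,\theta\wedge\omega_\varphi^j\wedge\omega_0^{n-1-j}
 +\overline S\,E(\varphi).
\]
It is \textit{coercive} if $\MM\geq\delta J-C$ on the smooth K\"ahler potentials of $(X,\omega_0)$ for some $\delta>0$, where $J$ is Aubin's functional.
Let $\MM_D$ be the Mabuchi functional of the compact manifold $(D,\alpha|_D)$.

\begin{mtheorem}[Existence]\label{thm:A}
Suppose that $\MM$ and $\MM_D$ are coercive.
Then $\sigma>0$, and $\alpha$ contains a cscK metric of Poincar\'e type, with potential $-\frac2\sigma\log t+O(1)$.
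It is the limit in $C^\infty_{\rm loc}(X\setminus D)$ of a sequence of cscK metrics with cone angles tending to zero.
\end{mtheorem}

Coercivity excludes holomorphic vector fields with zeros.
Apart from this restriction, the hypotheses are also necessary.

\begin{mtheorem}\label{thm:B}
Suppose that no nonzero holomorphic vector field on $D$, or on $X$ tangent to $D$, has a zero.
Then $\alpha$ contains a cscK metric of Poincar\'e type if and only if $\MM$ and $\MM_D$ are coercive.
\end{mtheorem}

\begin{mcorollary}\label{cor:C}
Let $(X,\mathcal L)$ be a polarized manifold of dimension at least two.
There is $k_0$ such that, for every $k\geq k_0$ and every smooth $D\in|k\mathcal L|$, the affine manifold $X\setminus D$ carries a cscK metric of Poincar\'e type in $c_1(\mathcal L)$.
\end{mcorollary}

Theorem~\ref{thm:B} is the conjecture of \cite{Sze,AAS} with stability expressed by coercivity, as in the theorem of Chen--Cheng.
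We do not derive coercivity from algebraic K-stability.
We also do not treat extremal metrics or divisors with normal crossings.

\subsection{Outline of the proof of existence}
Let $\varphi$ be the potential of a cscK metric with small cone angle $2\pi\beta$.
For $y>0$, let $\psi_y$ be the envelope of $\varphi+yt$ in the class $\alpha-y[D]$.
Its Monge--Amp\`ere measure is that of $\varphi$ with an end of volume about $y$ removed.
The restriction $\gamma_y=\psi_y|_D$ describes the solution at that scale, and in the model cusp it equals $\frac2\sigma\log y+O(1)$.

We prove three inequalities.
First, the end carries Mabuchi energy at most $Cy$, because $\varphi$ is a minimizer.
Second, convexity along a geodesic ray which pushes the end towards $D$ bounds this energy from below in terms of $\MM_D$ and the energy of $\gamma_y$.
Third, the ray opens a gap on which its volume form vanishes.
Convexity bounds the volume of the gap, and this gives a sharp differential inequality for the energy of $\gamma_y$.

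Together these show that $\gamma_y-\frac2\sigma\log y$ has bounded energy for $y\geq\beta$, uniformly in $\beta$.
We then bound the entropy of each end and obtain pointwise estimates.

\section{Preliminaries}\label{sec:prelim}

Put $\omega_y=\omega_0-y\Theta$, $\alpha_y=[\omega_y]$, $V_y=\alpha_y^n$, and $v_y=\alpha_y^{n-1}\cdot[D]$.
Then $V_y'=-nv_y$, and we write $v=v_0$.
Choose $L$ with $\pm\Theta\leq L\omega_0$ and a small $x_1\leq1/(6L)$, which we may decrease finitely many times.
The constants $c,C>0$ never depend on the cone angle.

\subsection{Energy pairings}
Let $Y$ be $X$ or $D$, of dimension $d$.
Consider pairs $A_i=(\theta_i,w_i)$, where $\theta_i$ is a smooth closed $(1,1)$-form and $w_i$ is a difference of bounded quasi-psh functions.
The energy pairing \cite{BJ}
\[
 \la A_0,\dots,A_d\ra_Y=\sum_{i=0}^d\int_Yw_i\bigwedge_{j<i}\theta_j\wedge\bigwedge_{j>i}(\theta_j+\ddc w_j)
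\]
is symmetric and multilinear.
We omit the subscript when $Y=X$, and abbreviate $(\theta_i,0)$ to $\theta_i$.
Integration by parts gives
\begin{equation}\label{eq:restrict}
 \int_Xt\bigwedge_{i=1}^n(\theta_i+\ddc w_i)-\int_Xt\bigwedge_{i=1}^n\theta_i
 =\la\Theta,A_1,\dots,A_n\ra-\la A_1,\dots,A_n\ra_D .
\end{equation}

For $w\in\PSH(Y,\omega_y)$, write $A=(\omega_y,w)$ and $\MA(w)=(\omega_y+\ddc w)^d$; the value of $y$ will be clear from the context.
Set
\begin{gather*}
 E(w)=\frac{\la A^{d+1}\ra_Y}{d+1},\qquad J(w)=\int_Yw\,\omega_y^d-E(w),\qquad
 \|w\|=1+|\sup w|+J(w),\\
 I(w,w')=\int_Y(w-w')(\MA(w')-\MA(w)),\qquad
 \RE_\chi(w)=-\la\chi,A^d\ra_Y+d\,\frac{[\chi]\cdot\alpha_y^{d-1}}{\alpha_y^d}E(w).
\end{gather*}
We use the following standard facts for potentials of finite energy \cite{BBGZ,BBEGZ,BJ,DGL}.
\begin{enumerate}
\item[(E1)] Pairings of such potentials $w_i$ and fixed forms are bounded by $C\max\|w_i\|$. So are the integrals of $|w_0|$ against their mixed Monge--Amp\`ere measures.
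\item[(E2)] $I$ satisfies a quasi-triangle inequality. It is comparable to $E(w)-E(w')-\int(w-w')\MA(w)$, and to $E(\lambda w+(1-\lambda)w')-\lambda E(w)-(1-\lambda)E(w')$ for $\frac13\leq\lambda\leq\frac23$.
\item[(E3)] There is $\kappa\in(0,\frac12)$ such that, if $1+J\leq N$ for all potentials involved,
\begin{gather*}
 |J(w)-J(w')|+|\RE_\chi(w)-\RE_\chi(w')|\leq CI(w,w')^\kappa N^{1-\kappa},\\
 \Big|\int_Yw''(\MA(w)-\MA(w'))\Big|\leq CJ(w'')^\kappa I(w,w')^\kappa N^{1-2\kappa}.
\end{gather*}
\item[(E4)] For every $p>0$, we have $\log\int_Ye^{-pw}\omega_0^d\leq C_p\|w\|$.
\end{enumerate}

If $w$ is $\omega_y$-psh, then $\widetilde w=w/(1+Ly)$ is $\omega_0$-psh.
Replacing $(\omega_y,w)$ by $(\omega_0,\widetilde w)$ changes the quantities in (E1) by $O(y\max\|w_i\|)$.

\begin{lemma}\label{lem:average}
Let $w_y\in\PSH(Y,\omega_y)$ be a continuous family of bounded potentials, for $y$ in a compact subset of $[0,\eta]$.
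Suppose that $1+J(w_y)\leq N$ and $I(\widetilde w_y,\widetilde w_z)\leq\eta N$.
Let $w\in\PSH(Y,\omega_0)$ have finite energy, with $\MA(w)$ proportional to an average of the measures $\MA(w_y)$.
If $\eta$ is small, then for a fixed $\kappa'>0$,
\[
 |J(w)-J(\widetilde w_y)|+|\RE_\chi(w)-\RE_\chi(\widetilde w_y)|\leq C\eta^{\kappa'}N .
\]
\end{lemma}

\begin{proof}
Normalize all suprema to be zero.
In the integral defining $I(w,\widetilde w_y)$, write $\MA(w)$ as an average.
Replace each $\MA(w_z)$ by $\MA(\widetilde w_z)$ and apply (E3).
This gives $I(w,\widetilde w_y)\leq C\eta^\kappa(N+J(w))$.
By (E2), $J(w)\leq CN$ when $\eta$ is small, and (E3) completes the proof.
\end{proof}

\subsection{The Mabuchi functional with a cone angle}
For $0\leq\beta\leq1$, put $\mu_\beta=e^{(1-\beta)t}dV$ and $\theta_\beta=\theta+\beta\Theta$.
Write $\Ent(\nu|\nu')=\int\log(d\nu/d\nu')\,d\nu$.
The Mabuchi functional of angle $2\pi\beta$ in the class $\alpha_x$ is
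\[
 \MM_{\beta,x}(w)=\Ent(\MA(w)|\mu_\beta)+\RE_{\theta_\beta}(w).
\]
We write $\MM_\beta=\MM_{\beta,0}$, so that $\MM_0=\MM$. Then
\begin{equation}\label{eq:angle}
 \MM_{\beta,x}(w)=\MM_{0,x}(w)+\beta\int_Xt\,\MA(w)+O\big(\beta(1+J(w))\big).
\end{equation}

For $\beta>0$, the functional is convex along weak geodesics of finite energy and is lower semicontinuous for the distance $d_1$.
Every finite energy potential is a $d_1$-limit of smooth K\"ahler potentials along which the functional converges.
These results are proved in \cite{BDL17}.

By \cite{Zheng}, if $\MM_{\beta,x}$ is coercive, it is minimized by a cscK metric with cone angle $2\pi\beta$.
We use this for $\beta=1/m$, where $m$ is an integer.
In the local covers $z_1=\zeta^m$, the metric is then equivalent to a smooth one.
It is therefore a smooth orbifold metric, by elliptic regularity.

\subsection{Integrability near the divisor}

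\begin{lemma}\label{lem:OT}
Let $w\in\PSH(X,\omega_y)$ be bounded, with $\|w\|\leq C_0$.
For $p>0$ and $0<x\leq1$,
\[
 x\int_Xe^{-pw}e^{(1-x)t}dV\leq C(p,C_0)\int_De^{-pw}\omega_0^{n-1}.
\]
\end{lemma}

\begin{proof}
Denote the last integral by $Q$; it is bounded below by a positive constant.
Work in a polydisc in which $D=\{z_1=0\}$.
The Ohsawa--Takegoshi theorem with gain \cite{MV} gives a holomorphic function $h$, equal to one on $D$, with
\[
 x\int|h|^2e^{-pw}|z_1|^{2x-2}dV\leq CQ .
\]
Since $w\leq C_0$, we have $|h-1|^2\leq C|z_1|^2Q/x$ on a smaller polydisc.
Thus $|h|\geq\frac12$ where $e^t\geq C'Q/x$, which proves the estimate on that region.
The complementary region contributes at most $C'Q\int_Xe^{-pw}dV$, and we apply (E4).
\end{proof}

\section{Envelopes and weak geodesic rays}\label{sec:envelopes}

In this section and the next, $0<\beta\leq1$, and $\varphi$ is a continuous $\omega_0$-psh function which is smooth on $X\setminus D$.
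We assume that $\sup\varphi=0$ and $\MM_\beta(\varphi)<\infty$, and write $\mu=\MA(\varphi)$.
We first remove the end by an envelope, and then move it along a geodesic ray.

\subsection{Envelopes and contact sets}
For $0\leq y\leq2x_1$, define
\[
 \psi_y=\sup\{w\in\PSH(X,\omega_y):w\leq\varphi+yt\},\qquad P_y=\psi_y-yt,\qquad K_y=\{P_y=\varphi\}.
\]
Put $\Psi_y=(\omega_y,\psi_y)$ and $\gamma_y=\psi_y|_D$.
The family $\psi_y$ is concave in $y$, with $\psi_0=\varphi$ and $\psi_y\leq C$.
Hence $P_y$ and $K_y$ decrease with $y$.

For $y>0$, the obstacle tends to $+\infty$ along $D$ and can be replaced by a smooth one.
By \cite{BermanEnv}, $\ddc\psi_y$ is bounded, locally uniformly in $y>0$.
Concavity and Hartogs' lemma show that the family is jointly continuous, including at $y=0$.
As for the rooftop envelopes in \cite[Lemma~2.4]{Yao}, we have
\begin{equation}\label{eq:contact}
 \MA(\psi_y)=\mathbf1_{K_y}\mu,\qquad \mu(K_y)=V_y .
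\end{equation}

For $0<z<y$, put
\[
 g=P_z-P_y\geq0,\qquad
 \Sigma=\sum_{j=0}^{n-1}(\omega_y+\ddc\psi_y)^j\wedge(\omega_z+\ddc\psi_z)^{n-1-j}.
\]
Equation \eqref{eq:contact} and integration by parts give, for $w$ with bounded $\ddc w$,
\begin{equation}\label{eq:green}
 \int_Xg\,\ddc w\wedge\Sigma=\int_{K_z\setminus K_y}w\,d\mu-(y-z)\int_Dw\,\Sigma .
\end{equation}

\subsection{The geodesic ray}
Fix $0<x\leq2x_1$. For $0\leq y\leq x$ and $R\geq0$, set
\[
 \varphi_{y,R}=\max_{y\leq z\leq x}\{\psi_z-(z-y)(t-R)\},\qquad A_{y,R}=(\omega_y,\varphi_{y,R}).
\]
This function is continuous and $\omega_y$-psh, and it restricts to $\gamma_y$ on $D$.
By \cite{RWN,Darvas}, the path $\varphi_R=\varphi_{0,R}=\max_{z\leq x}(P_z+zR)$ is a weak geodesic ray starting at $\varphi$.

\begin{lemma}\label{lem:ray}
Let $A=(\chi,b)$ with $b$ smooth. As $R\to\infty$,
\begin{align*}
 \la A,A_{y,R}^n\ra&=\la A,\Psi_x^n\ra+n\int_y^x\Big[\la A,\Psi_z^{n-1}\ra_D+R\,[\chi]\cdot\alpha_z^{n-1}-\int_Xt\,\chi\wedge\omega_z^{n-1}\Big]dz+o(1),\\
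 E(\varphi_{y,R})&=E(\psi_x)+\int_y^x\Big[\la\Psi_z^n\ra_D+RV_z-\int_Xt\,\omega_z^n\Big]dz+o(1).
\end{align*}
\end{lemma}

\begin{proof}
We prove this for every continuous concave family $\psi_z\in\PSH(X,\omega_z)$.
Both sides are Lipschitz in the family for the supremum norm, uniformly in $R$.
Replace the family by a Bernstein polynomial in $z$, smooth its coefficients by Richberg's theorem, and subtract a small multiple of $z^2$.
We may then assume that it is smooth and strictly concave.

In this case $\partial_y\varphi_{y,R}=t-R-(t-R-\partial_y\psi_y)_+$, and $\varphi_{y,R}=\psi_y$ where the positive part is nonzero.
By \eqref{eq:restrict},
\[
 \begin{aligned}
 -\frac1n\frac{d}{dy}\la A,A_{y,R}^n\ra
 ={}&\la A,\Psi_y^{n-1}\ra_D+R\,[\chi]\cdot\alpha_y^{n-1}-\int_Xt\,\chi\wedge\omega_y^{n-1}\\
 &+\int_X(t-R-\partial_y\psi_y)_+(\chi+\ddc b)\wedge(\omega_y+\ddc\psi_y)^{n-1}.
 \end{aligned}
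\]
The last integral tends to zero uniformly in $y$.
Since $\varphi_{x,R}=\psi_x$, integration gives the first formula.
The second follows from the same calculation.
\end{proof}

The energy is affine along a geodesic, so Lemma~\ref{lem:ray} implies
\begin{equation}\label{eq:energy}
 E(\varphi)-E(\psi_x)=\int_0^x\Big[\la\Psi_y^n\ra_D-\int_Xt\,\omega_y^n\Big]dy .
\end{equation}
For line bundles, this formula is due to Witt Nystr\"om \cite{WN}.
Together with $\psi_y\leq C$ and concavity in $y$, it gives
\begin{equation}\label{eq:coarse}
 \|\psi_x\|+\int_0^{2x_1}\|\gamma_y\|\,dy+\sup_{x_1/2\leq y\leq3x_1/2}\|\gamma_y\|\leq C\|\varphi\| .
\end{equation}

Define
\[
 \Phi_\beta(x)=\beta(V_0-V_x)+\int_0^x\big(\overline S_\beta V_y-n[\theta_\beta]\cdot\alpha_y^{n-1}\big)dy,
 \qquad \overline S_\beta=\frac{n[\theta_\beta]\cdot\alpha^{n-1}}{V_0}.
\]
The integrand vanishes at zero, and its derivative there is $nv\sigma+O(\beta)$. Thus
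\begin{equation}\label{eq:slope}
 \Phi_\beta(x)=nv\big(\beta x+\tfrac12\sigma x^2\big)+O(\beta x^2+x^3).
\end{equation}

\begin{proposition}\label{prop:convex}
For every $R\geq0$, we have $\MM_\beta(\varphi_R)\leq\MM_\beta(\varphi)+R\Phi_\beta(x)$.
Moreover, if $\MM$ is coercive, then $\sigma>0$.
\end{proposition}

\begin{proof}
The smooth K\"ahler potential $\phi_R=x\log(1+e^{R-t})$ differs from $\varphi_R$ by a function bounded independently of $R$.
A direct calculation gives $\MA(\phi_R)\leq Ce^tdV$.
By \eqref{eq:restrict} and Lemma~\ref{lem:ray},
\[
 \Ent(\MA(\phi_R)|\mu_\beta)\leq C+\beta\int_Xt\,\MA(\phi_R)=\beta R(V_0-V_x)+O(1).
\]
Applying Lemma~\ref{lem:ray} to the other terms, we obtain $\MM_\beta(\phi_R)\leq R\Phi_\beta(x)+O(1)$.
The geodesic segments from $\varphi$ to $\phi_{R'}$ converge to the ray as $R'\to\infty$, uniformly at each fixed time.
Convexity and lower semicontinuity now give the first assertion.

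The bound for $\phi_R$ also holds when $\beta=0$, and $J(\phi_R)=R\int_0^x(V_0-V_y)\,dy+O(1)$.
If $\MM\geq\delta J-C$, letting $R\to\infty$ and then $x\to0$ gives $\sigma\geq\delta$.
\end{proof}

\section{The Mabuchi energy of the end}\label{sec:end}

In this section, we assume that $\sigma>0$ and that $\MM_D$ is coercive.
We bound from below the energy lost when $\varphi$ is replaced by $\psi_x$.
Put $a=2/\sigma$ and, using the functionals of $D$, define
\[
 q(y)=(1+Ly)E(\widetilde\gamma_y),\qquad Y(y)=av\log y-q(y),\qquad N(y)=\|\gamma_y-a\log y\| .
\]
Then $N$ is comparable to $1+|Y|+J(\widetilde\gamma_y)$.

The functions $q$ and $\bar q(y)=\int_D\gamma_y\,\omega_0^{n-1}$ are concave, and $\bar q-q=(1+Ly)J(\widetilde\gamma_y)$.
The interior estimates for concave functions therefore give
\begin{equation}\label{eq:concave}
 \sup_{[y/2,2y]}\big(N+y|q'|\big)\leq CN^*(y),\qquad N^*(y)=\frac1y\int_{y/4}^{4y}N(z)\,dz .
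\end{equation}

\begin{proposition}\label{prop:end}
There are $c,C>0$ with the following property.
For every $\varepsilon>0$ there are $x_\varepsilon,C_\varepsilon>0$, independent of $\varphi$, such that for $\beta\leq x\leq x_\varepsilon$,
\[
 \MM_\beta(\varphi)-\MM_{\beta,x}(\psi_x)\geq
 \int_0^x(cN-CY_-)\,dy-\varepsilon\int_0^{4x}N\,dy-C_\varepsilon x\|\varphi\| .
\]
\end{proposition}

\begin{proof}
We divide the moving part of $\MA(\varphi_R)$ into layers, and estimate their entropies as $R\to\infty$.
Fix a small $\eta>0$, assume $x\leq\eta$, and put
\[
 y_i=(1-\eta)^ix,\qquad N_i=N^*(y_i),\qquad
 s_i=\frac{\psi_{y_{i-1}}-\psi_{y_i}}{y_{i-1}-y_i},\qquad
 \lambda_i=\MA(\varphi_{y_{i+1},R})-\MA(\varphi_{y_i,R}).
\]

\subsubsection*{The layers}
For $z<y$, we have $\varphi_{z,R}\geq\varphi_{y,R}-(y-z)(t-R)$.
On the set where equality holds, Demailly's inequality gives $\MA(\varphi_{z,R})\geq\MA(\varphi_{y,R})$.
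On its complement, concavity gives $\varphi_{y,R}=\psi_y$ and $t\geq R+s_0$, so $\MA(\varphi_{y,R})$ vanishes there for large $R$.

Consequently, for fixed $k$ and large $R$, we have a decomposition into positive measures
\[
 \MA(\varphi_R)=\MA(\psi_x)+\sum_{i<k}\lambda_i+\lambda',\qquad \lambda'(X)=V_0-V_{y_k}.
\]
By concavity, $\lambda_i$ is supported in $U_i=\{s_i\leq t-R\leq s_{i+2}\}$, and $\lambda'$ is supported in $\{t\geq R+s_0\}$.
Lemma~\ref{lem:ray}, with $A=(0,b)$, shows that $\lambda_i$ converges weakly to the measure
\[
 m_i\nu_i=n\int_{y_{i+1}}^{y_i}\MA(\gamma_y)\,dy
\]
on $D$, where $m_i=V_{y_{i+1}}-V_{y_i}$ and $\nu_i$ is a probability measure.

\subsubsection*{The entropy of a layer}
The entropy of a sum of positive measures is at least the sum of their entropies.
By Jensen's inequality, $\Ent(\lambda'|\mu_\beta)-\beta R\lambda'(X)$ is bounded below by a quantity independent of $R$ which tends to zero as $k\to\infty$.

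Let $dV_D$ be the residue of $e^tdV$ on $D$; its Ricci form is $\theta|_D$.
Put $\ell_i=s_{i+2}-s_i\geq0$.
For a continuous function $b$, we have $\int_{U_i}e^be^tdV\to\int_De^b\ell_i\,dV_D$, and Jensen's inequality gives
\[
 \Ent(\lambda_i|\mu_\beta)\geq\int(b+\beta R+\beta s_i)\,d\lambda_i+m_i\log m_i-m_i\log\int_{U_i}e^be^tdV .
\]
Let $R\to\infty$, replace $b$ by $b-\log(1+\ell_i)$, and take the supremum over $b$.
We obtain
\[
 \liminf_{R\to\infty}\frac{\Ent(\lambda_i|\mu_\beta)-\beta Rm_i}{m_i}
 \geq\Ent(\nu_i|dV_D)+\log m_i-\log\int(1+\ell_i)\,d\nu_i+\beta\int s_i\,d\nu_i .
\]
By (E1) and \eqref{eq:concave}, $\int(1+\ell_i)\,d\nu_i\leq C_\eta N_i/y_i$.
Since $s_i\geq(\psi_{x_1}-\psi_{y_i})/(x_1-y_i)$, by \eqref{eq:coarse} we also have $\int s_i\,d\nu_i\geq-C(\|\varphi\|+N_i)$.
The right-hand side is therefore at least
\begin{equation}\label{eq:layer}
 \Ent(\nu_i|dV_D)+2\log y_i-C\eta N_i-C_\eta\|\varphi\| .
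\end{equation}

\subsubsection*{Coercivity on the divisor}
Let $y,z\in[y_{i+1},y_i]$.
Concavity of $\gamma_y$, (E2), and \eqref{eq:concave} imply
\[
 cI(\widetilde\gamma_y,\widetilde\gamma_z)\leq q\Big(\frac{y+z}2\Big)-\frac{q(y)+q(z)}2\leq C\eta N_i .
\]
Solve $\MA(w)=v\nu_i$ on $(D,\omega_0)$.
Applying $\MM_D(w)\geq\delta J(w)-C$ and Lemma~\ref{lem:average}, we obtain
\begin{equation}\label{eq:coerciveD}
 v\Ent(\nu_i|dV_D)\geq\delta J(\widetilde\gamma_y)-\RE_\theta(\widetilde\gamma_y)-C\eta^{\kappa'}N_i-C .
\end{equation}

\subsubsection*{Completion of the proof}
By Lemma~\ref{lem:ray} and \eqref{eq:coarse}, the difference
\[
 \RE_{\theta_\beta}(\varphi_R)-\RE_{\theta_\beta}(\psi_x)-R\big(\Phi_\beta(x)-\beta(V_0-V_x)\big)
\]
converges to
\[
 n\int_0^x\big[\RE_\theta(\widetilde\gamma_y)-\sigma q(y)+O(x\|\gamma_y\|)\big]dy+O(x\|\varphi\|).
\]
Here $\|\gamma_y\|\leq C(N(y)+|\log y|)$.
Insert \eqref{eq:coerciveD} into \eqref{eq:layer}, multiply by $m_i=nv(y_i-y_{i+1})(1+O(x))$, and sum over $i$.
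The terms $\RE_\theta(\widetilde\gamma_y)$ cancel, and $2v\log y-\sigma q=\sigma Y$.
Using Proposition~\ref{prop:convex} and letting $k\to\infty$, we find
\[
 \MM_\beta(\varphi)-\MM_{\beta,x}(\psi_x)\geq
 n\int_0^x\big[\delta J(\widetilde\gamma_y)+\sigma Y\big]dy
 -C(\eta+\eta^{\kappa'})\int_0^{4x}N\,dy-C_\eta x\|\varphi\| .
\]
The proposition follows by choosing $\eta$ small.
\end{proof}

\section{Uniform estimates for the entropy tails}\label{sec:tails}

In this section and the next, we assume the hypotheses of Theorem~\ref{thm:A}.
We take $\beta=1/m$ with $m$ large.

Given a K\"ahler potential in $\alpha_x$, Yau's theorem provides one in $\alpha$ with proportional volume form.
Lemma~\ref{lem:average} and \eqref{eq:angle} then give, after decreasing $x_1$,
\[
 \MM_{\beta,x}\geq\delta J-C,\qquad 0\leq x\leq x_1,
\]
with uniform constants.
Each $\MM_{\beta,x}$ is thus minimized by an orbifold cscK metric, and these minimizers have uniformly bounded $J$.
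From now on $\varphi$ is the minimizer for $x=0$, with $\sup\varphi=0$.

\subsection{An upper bound for the energy of the end}

\begin{lemma}\label{lem:upper}
For $0<x\leq x_1$, we have $\MM_\beta(\varphi)-\MM_{\beta,x}(\psi_x)\leq Cx$.
\end{lemma}

\begin{proof}
It suffices to prove that $x\mapsto\inf\MM_{\beta,x}$ is uniformly Lipschitz.
It is continuous by Lemma~\ref{lem:average}, applied with any $\omega_x$ as the reference form.
Let $w$ be the minimizer in $\alpha_x$ with $\sup w=0$, and write $\omega=\omega_x+\ddc w$ and $\omega^n=f\mu_\beta$.
The same function $w$ is a K\"ahler potential in the nearby classes, and
\[
 \frac{d}{dz}\Big|_{z=x}\MM_{\beta,z}(w)=-n\int_X\log f\;\Theta\wedge\omega^{n-1}+O(1).
\]
It remains to bound $\int|\log f|\,\omega_x\wedge\omega^{n-1}$.

The measure $t^{-2}e^tdV$ is finite, and a small multiple of $-\log t$ is a potential of finite energy.
By (E1) and the bound for the entropy, it follows that $\int|\log f|\,\omega^n\leq C$.
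For a large fixed $b$, the function $G=\log f+bw$ satisfies
\[
 \Delta_\omega G=\tr_\omega(\theta_\beta-b\omega_x)+bn-S_\omega\leq C-\tr_\omega\omega_x .
\]
Multiplying by $G_-$ and using $\int G_-\Delta_\omega G\,\omega^n\geq0$, we obtain $\int G_-\,\omega_x\wedge\omega^{n-1}\leq C$.
Moreover,
\[
 \int_XG\,\omega_x\wedge\omega^{n-1}=\int_XG\,\omega^n-\frac1n\int_Xw\,\Delta_\omega G\;\omega^n=O(1)
\]
by the same equation and (E1).
These two bounds prove the lemma.
\end{proof}

\subsection{The gap opened by the ray}
Berman \cite{BermanStrict} described a geodesic ray whose volume form vanishes on a growing collar; see \cite{Yao} for related degeneration on ALE manifolds.
We use such a collar quantitatively.
In the toric case, the next estimate corresponds to testing Abreu's equation against a simple piecewise linear function \cite{Don}.

On $X\setminus D$, let $G_x\geq0$ be minus the right derivative of $y\mapsto P_y$ at $x$.
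Let $\xi\in[0,2x_1]$ be the largest $y$ for which $P_y=\varphi$.

\begin{lemma}\label{lem:gap}
For $0<x<2x_1$, we have
\[
 \mu(\{\xi<x,\ G_x<R\})\leq R\Phi_\beta(x)+o(R)\qquad\text{as }R\to0 .
\]
\end{lemma}

\begin{proof}
By concavity, $G_x$ is an infimum of continuous functions, so the set in question is open.
On it, $\varphi_R=P_x+xR$, and hence $\MA(\varphi_R)=0$ by \eqref{eq:contact}.

Write $\MA(\varphi_R)=f_R\mu$ and $w=\varphi_R-\varphi$, and use the orbifold metric $\omega_\varphi$ as the reference metric.
Its Ricci form is bounded, so integration by parts gives
\[
 \MM_\beta(\varphi_R)-\MM_\beta(\varphi)
 =\int_X(f_R\log f_R-f_R+1)\,d\mu+\int_Xw\,(\overline S_\beta-S_{\omega_\varphi})\,d\mu+O\big(I(\varphi_R,\varphi)\big).
\]
The implicit constant may depend on $\varphi$.
The first integral is at least $\mu(\{f_R=0\})$, and the second vanishes.

Finally, $w/R\to\min\{\xi,x\}$ boundedly, and
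\[
 \int_X\min\{\xi,x\}\,d\mu=\int_0^xV_y\,dy=\frac{E(\varphi_R)-E(\varphi)}R .
\]
By (E2), $I(\varphi_R,\varphi)=o(R)$.
Proposition~\ref{prop:convex} completes the proof.
\end{proof}

\begin{proposition}\label{prop:sharp}
For $0<y\leq x_1$, we have $q(y)\leq av\log(y+a\beta)+C$.
\end{proposition}

\begin{proof}
We derive a lower bound for $-q''$.
Fix $r>0$, put $\lambda=r/(1+r)$, and for small $h>0$ define
\[
 w_x=\psi_x-\lambda\psi_{x+h}-(1-\lambda)\psi_{x-rh}\geq0 .
\]
The function $(y,\gamma)\mapsto(1+Ly)E(\gamma/(1+Ly))$ is concave, and $\MA(\widetilde\gamma_x)\geq(1-Cx)\MA(\gamma_x)$.
Therefore
\begin{equation}\label{eq:defect}
 q(x)-\lambda q(x+h)-(1-\lambda)q(x-rh)\geq(1-Cx)\int_Dw_x\MA(\gamma_x).
\end{equation}

Apply \eqref{eq:green} to $w_x$ with $y=x$, divide by $x-z$, and let $z\uparrow x$.
We have $\ddc w_x\leq\omega_x+\ddc\psi_x$.
The quotient $g/(x-z)$ increases to an integrable function which vanishes on $K_x$.
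The measures $(\omega_x+\ddc\psi_x)\wedge\Sigma$ have bounded densities and converge weakly to $n\MA(\psi_x)$.
Hence the left-hand side has nonpositive upper limit, and
\[
 \limsup_{z\uparrow x}\frac1{x-z}\int_{\{z\leq\xi<x\}}w_x\,d\mu\leq n\int_Dw_x\MA(\gamma_x).
\]

Let $\zeta\geq0$ be a test function on $(0,2x_1)$.
Where $\xi=x$, we have $w_x=\lambda(P_x-P_{x+h})=\lambda\int_x^{x+h}G_y\,dy$.
Since $\xi_*\mu=nv_x\,dx$ on $(0,2x_1)$, integration of the last inequality gives
\begin{equation}\label{eq:fubini}
 n\int\zeta(x)\int_Dw_x\MA(\gamma_x)\,dx\geq\lambda\int\Big(\int_{\{y-h<\xi<y\}}\zeta(\xi)\,G_y\,d\mu\Big)dy .
\end{equation}
The set $\{y-h<\xi<y\}$ has mass $nv_yh+o(h)$.
By Lemma~\ref{lem:gap} and the layer cake formula, for each fixed $y$,
\[
 \liminf_{h\to0}\frac1{h^2}\int_{\{y-h<\xi<y\}}G_y\,d\mu\geq\frac{(nv_y)^2}{2\Phi_\beta(y)} .
\]

After division by $h^2$, the left-hand side of \eqref{eq:defect} converges to $-\frac r2q''$ as a distribution.
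Apply Fatou's lemma in \eqref{eq:fubini}, and then let $r\to0$.
By \eqref{eq:slope},
\[
 -q''(y)\geq(1-Cy)\frac{nv_y^2}{\Phi_\beta(y)}\geq\frac{av}{(y+a\beta)^2}-\frac Cy .
\]
Thus $q-av\log(y+a\beta)-Cy\log y$ is concave.
Its value and slope at $x_1$ are bounded by \eqref{eq:coarse}, so it is bounded above.
\end{proof}

\begin{proposition}\label{prop:traces}
There is $x_2>0$ such that $\int_0^{4x}N\,dy\leq Cx$ for $\beta\leq x\leq x_2$.
In particular, $N(y)\leq C(1+\beta/y)$ for $0<y\leq x_2$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:sharp} gives $Y_-\leq C+av\log(1+a\beta/y)$, so $\int_0^xY_-\leq Cx$ when $x\geq\beta$.
Put $Z(x)=x^{-1}\int_0^xN$.
Choose $\varepsilon=c/8$ in Proposition~\ref{prop:end}, and let $x_2=x_\varepsilon$.
Together with Lemma~\ref{lem:upper}, this gives
\[
 Z(x)\leq C+\tfrac12Z(4x),\qquad \beta\leq x\leq x_2 .
\]
By \eqref{eq:coarse}, $Z$ is bounded on $[x_2,4x_2]$.
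Iteration proves the first assertion, and \eqref{eq:concave} gives the second.
\end{proof}

\subsection{The entropy of the end}
We use the reference metrics of \cite{Gue}.
Adding a constant to $t$, we may assume that $t\geq a/x_1$. Put
\[
 \hat t=\frac{1-e^{-\beta t}}\beta,\qquad \tau=\log\hat t,\qquad
 \hat\omega=\omega_0-a\,\ddc\tau
 =\omega_0-\frac{ae^{-\beta t}}{\hat t}\Theta+\frac{ae^{-\beta t}}{\hat t^{\,2}}dt\wedge d^ct .
\]
The volume form $\hat\omega^n$ is uniformly comparable to $\hat t^{-2}\mu_\beta$.
Define $u$ and $F$ by
\[
 \varphi=-a\tau+u,\qquad \mu=e^F\hat\omega^n .
\]
The proof of Lemma~\ref{lem:upper} shows that $\int_XF_+\,d\mu\leq C$.
We now improve this bound on the end.

\begin{proposition}\label{prop:tail}
For $\beta\leq x\leq x_2$, we have $\int_{X\setminus K_x}(F_++\beta t)\,d\mu\leq Cx$.
\end{proposition}

\begin{proof}
Let $y=2^{-j}x$ and $z=y/2$, and use $g$ and $\Sigma$ from \eqref{eq:green}.
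Write
\[
 \Lambda=K_z\setminus K_y,\qquad \hat\psi=\psi_y-a\log y,\qquad N^*=N^*(y),\qquad \Xi=\int_Xg\,\omega_y\wedge\Sigma .
\]
By \eqref{eq:restrict},
\begin{equation}\label{eq:step}
 \la\Psi_z-\Psi_y,A_1,\dots,A_n\ra=\int_Xg\bigwedge_i(\theta_i+\ddc w_i)+\frac y2\la A_1,\dots,A_n\ra_D+O(y).
\end{equation}

First compute $E(\psi_z)-E(\psi_y)$ both by \eqref{eq:step} and by \eqref{eq:energy}.
All the pairings on $D$ which occur equal $nva\log y+O(N^*)$.
Hence $\int g\,(\omega_y+\ddc\psi_y)\wedge\Sigma\leq CyN^*$.
Applying \eqref{eq:green} to $\hat\psi$, we deduce
\[
 \Xi\leq CyN^*-\int_\Lambda\hat\psi\,d\mu .
\]

Let $\rho=y^2e^{(1-y)t}dV$, which has mass $O(y)$, and put $H_j=\Ent(\mathbf1_\Lambda\mu|\rho)\geq-Cy$.
By Lemma~\ref{lem:OT} and (E4), $\int e^{-p\hat\psi}d\rho\leq ye^{C_pN^*}$.
Jensen's inequality now gives, for every $p>0$,
\begin{equation}\label{eq:xi}
 \Xi\leq p^{-1}H_j+C_pyN^* .
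\end{equation}

Next use \eqref{eq:step} with one factor equal to $\theta_\beta$ or $\Theta$.
The integrals over $X$ are then $O(\Xi)$.
Since $\sigma a=2$ and $\mu(\Lambda)=\frac12nvy+O(y^2)$, we obtain
\[
 \RE_{\theta_\beta}(\psi_z)-\RE_{\theta_\beta}(\psi_y)=-2\mu(\Lambda)\log y+O\big(\Xi+yN^*+\beta y|\log y|\big).
\]
With \eqref{eq:restrict}, we also obtain $\int_\Lambda t\,d\mu\leq C(N^*+\Xi)$.
Moreover,
\[
 \log\frac{d\mu}{d\mu_\beta}-2\log y=\log\frac{d\mu}{d\rho}+\beta t-yt .
\]
Taking $p$ large in \eqref{eq:xi}, we conclude that
\[
 \MM_{\beta,z}(\psi_z)-\MM_{\beta,y}(\psi_y)\geq\tfrac12H_j+\beta\int_\Lambda t\,d\mu-CyN^*-C\beta y|\log y| .
\]

Sum over $j\geq0$.
By \eqref{eq:contact} and uniform convergence, $\MM_{\beta,y}(\psi_y)\to\MM_\beta(\varphi)$ as $y\to0$.
Lemma~\ref{lem:upper} and Proposition~\ref{prop:traces} therefore give $\sum_jH_j+\beta\int_{X\setminus K_x}t\,d\mu\leq Cx$.

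Finally, $2\log(y\hat t)-yt\leq C$, so $F\leq\log(d\mu/d\rho)+\beta t+C$.
The integral over $\Lambda$ of the positive part of this logarithm is at most $H_j+Cy$.
This proves the proposition.
\end{proof}

\section{Pointwise estimates and existence}\label{sec:existence}

We now bound $u$ and $F$ independently of $\beta$.
The metrics $\hat\omega$ have uniformly bounded geometry in quasi-coordinates.
Near $D$, these are obtained from unit balls for the hyperbolic metric of the disc $\{|\zeta|<1\}$, where $z_1=\zeta^m$; compare \cite{Kob,TY,Gue}.

More precisely, every point is the center of a locally biholomorphic map from the unit ball to the orbifold.
In this chart $\hat\omega$ is uniformly equivalent to the Euclidean metric, and $\hat\omega$ and $d\tau$ have uniformly bounded derivatives.
For $T\leq1/\beta$, put
\[
 \Av_T(h)=T\int_{\{T/C_0\leq\hat t\leq C_0T\}}h\,\hat\omega^n ,
\]
with $C_0$ large and fixed.
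If $h\geq0$ is a function on $X$, its integral over a chart centered where $\hat t=T$ is at most $C\Av_T(h)$.
The formula for $\hat\omega$ also gives
\begin{equation}\label{eq:av}
 \Av_T(h)\leq\frac CT\int_Xh\,e^{(1-1/T)t}dV .
\end{equation}

Write $\Delta$ and $\tr$ for the Laplacian and trace of $\omega_\varphi$.
The cscK equation becomes
\begin{equation}\label{eq:cscK}
 \Delta F=\tr\Ric(\hat\omega)-\overline S_\beta,\qquad \Delta u=n-\tr\hat\omega .
\end{equation}
Let $B=2+\|u\|_{L^\infty}$.
We first prove estimates which are linear in $B$.

\subsection{The volume form}
We begin by locating the contact sets. We claim that
\begin{equation}\label{eq:locate}
 K_y\subset\{t\leq CB/y\},\qquad 0<y\leq x_2 .
\end{equation}
Take $T=C_1/y$, with $C_1$ so large that $\{t\geq T\}$ is covered by small holomorphic discs transverse to $D$ with boundary in $\{t=T\}$.
The maximum principle on these discs gives $\psi_y\leq-a\tau(T)+B+C$.
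Since $\hat t/t$ is decreasing, on $K_y\cap\{t\geq T\}$ we have
\[
 yt=\psi_y-\varphi\leq a\log(t/T)+2B+C .
\]
This proves \eqref{eq:locate}.

Proposition~\ref{prop:tail}, with $x=C'B/T$, now implies
\begin{equation}\label{eq:tailT}
 \int_{\{t\geq T\}}(F_++\beta t)\,d\mu\leq\frac{CB}T,\qquad T\leq1/\beta .
\end{equation}
When this value of $x$ exceeds $x_2$, we use instead the global bound $\int_X(F_++\beta t)\,d\mu\leq C$.
It holds because $\int_{K_{x_2}}t\,d\mu\leq C$ by \eqref{eq:restrict}.

\begin{lemma}\label{lem:volume}
For every $T\leq1/\beta$, we have $\Av_T(e^{3F})\leq e^{CB}$.
\end{lemma}

\begin{proof}
As in \cite{CC1}, we use an auxiliary Monge--Amp\`ere equation.
Write $\max_T\Av_T(e^{3F})=e^{3\Gamma}$, attained at $T=e^{\tau_0}$.
Put $d=(1+(\tau-\tau_0)^2)^{1/2}$.
By \eqref{eq:cscK}, for a large fixed $b$,
\[
 Q=F-bu-d\qquad\text{satisfies}\qquad\Delta Q\geq\tr\omega_0-C_1 .
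\]
We may assume that $\Gamma$ exceeds any fixed multiple of $B$.
On the open set $U=\{Q>\Gamma/2\}$, we then have $F\geq\Gamma/4+d$.
In particular, $\mu(U)\leq C/\Gamma$.

We claim that $\int_Ut\,d\mu\leq CB$.
The region $\{t\geq1/\beta\}$ contributes at most $CB$ by \eqref{eq:tailT}.
Divide the remainder into annuli on which $t$ is comparable to $e^j$, and let $d_j$ be a value of $d$ there.
There are $O(\Gamma)$ annuli with $d_j\leq3\Gamma$, and each contributes at most $CB/\Gamma$ by \eqref{eq:tailT}.
Each of the others contributes at most $Ce^{3\Gamma-2d_j}$, because $e^F\leq e^{3F-2d}$ on $U$.
This proves the claim.

By \cite{Kol}, there is a continuous $\omega_0$-psh function $w$ with
\[
 \MA(w)=C_1^n\mathbf1_U\mu+c'\omega_0^n,\qquad \sup w=0,
\]
for some $0<c'\leq1$.
By (E3), $\int(-w)\,d\mu\leq C\|w\|^{1-\kappa}$, so $\|w\|\leq C$.
The claim and \eqref{eq:restrict} give $\|w|_D\|\leq CB$.
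Hence $\Av_T(e^{-3w})\leq e^{CB}$, by \eqref{eq:av}, Lemma~\ref{lem:OT}, and (E4).

The inequality for mixed Monge--Amp\`ere measures \cite{Dinew} gives $\tr\omega_0+\Delta w\geq C_1$ on $U$.
Thus $Q+w$ is subharmonic on $U$, and so $Q+w\leq\Gamma/2$ on $X$.
Taking the average at $T=e^{\tau_0}$, we find $3\Gamma\leq\frac32\Gamma+CB$.
\end{proof}

\subsection{The \texorpdfstring{$C^0$}{C0} estimate}

\begin{proposition}\label{prop:C0}
We have $\|u\|_{L^\infty}+\|F\|_{L^\infty}\leq C$.
\end{proposition}

\begin{proof}
Fix $p\geq1$ and $T\leq1/\beta$, and put $y=\min\{x_2,1/(2pT)\}$.
On the region defining $\Av_T$, we have $u\geq\psi_y-a\log y-yt-C_p$.
By \eqref{eq:av}, Lemma~\ref{lem:OT}, (E4), and Proposition~\ref{prop:traces},
\begin{equation}\label{eq:exp}
 \Av_T(e^{-pu})\leq C_p .
\end{equation}

We apply B\l ocki's argument \cite{Blocki} in a chart centered at a minimum of $u$.
Choose a potential $h$ of $\hat\omega$ with $h(0)=0$ and $h\geq c|z|^2$ on a ball of fixed radius.
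For a small fixed $c_1>0$, the set $U=\{u+h<\min u+c_1\}$ is relatively compact in this ball.
Ko\l odziej's estimate \cite{Kol} gives $\|e^F\|_{L^2(U)}\geq c$.
By H\"older's inequality and Lemma~\ref{lem:volume}, $U$ has volume at least $e^{-CB}$.
Comparing with \eqref{eq:exp}, we obtain
\begin{equation}\label{eq:lower}
 B_-:=\max u_-\leq CB/p+C_p .
\end{equation}

For the upper bound, note that $u\leq a\log t$.
Thus $u\leq C\log B$ on $\{t\leq3C_2B\}$, where $C_2$ is large and fixed.
Let $C_2B\leq T\leq1/\beta$.
Choose a concave increasing function $\chi(t)$, equal to $t$ for $t\leq T$ and constant for $t\geq4T$, with $-\chi''\geq c/T$ on $[2T,3T]$.
With $\Omega=\sum_j\omega_\varphi^j\wedge\hat\omega^{n-1-j}$, integration by parts gives
\begin{equation}\label{eq:flux}
 \int_X(u+B_-)(-\chi'')\,dt\wedge d^ct\wedge\Omega
 =\int_X\chi\,(\hat\omega^n-\mu)+\int_X(u+B_-)\,\chi'\,\Theta\wedge\Omega .
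\end{equation}
The last term is at most $C(1+B_-)$ by (E1).
The formula for $\hat\omega$ gives $\int\chi\,\hat\omega^n=nva\log T+O(1)$.

Take $y=CB/T$, so that $K_y\subset\{t\leq T\}$.
By \eqref{eq:restrict} and Proposition~\ref{prop:traces},
\[
 \int_X\chi\,d\mu\geq\int_Xt\,\MA(\psi_y)\geq nva\log T-C\log B .
\]
Hence \eqref{eq:flux} bounds the average of $u+B_-\geq0$ over $\{2T\leq t\leq3T\}$ by $C(B_-+\log B)$.
The mean value inequality gives the same bound for $u$ on $\{t=5T/2\}$.
The maximum principle for $\varphi$ on transverse discs extends it to $\{t\geq5/(2\beta)\}$, where $\tau$ has bounded oscillation.
Thus $B\leq C(B_-+\log B)$.
Taking $p$ large in \eqref{eq:lower} proves that $B\leq C$.

At a minimum of $F+bu$, equation \eqref{eq:cscK} bounds $\tr\hat\omega$, and so $F\geq-C$.
In a chart centered at a maximum of $F-bu$, the function $F-bu-|z|^2$ has Laplacian at least $-C$.
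On its upper contact set $U'$, the determinant of its real Hessian is therefore at most $Ce^{2F}$.
The Alexandrov--Bakelman--Pucci inequality gives $\int_{U'}e^{2F}\geq c$, and we may take $F\geq\max F-C$ on $U'$.
Since $\int e^{3F}\leq C$ in the chart, we conclude that $\max F\leq C$.
\end{proof}

\subsection{Higher order estimates and proof of existence}
The next lemma is the integral estimate of Chen--Cheng \cite{CC1}, with a weight which localizes it.

\begin{lemma}\label{lem:W2p}
Let $W=\tr_{\hat\omega}\omega_\varphi$. For every $p\geq2$, we have $\Av_T(W^p)\leq C_p$.
\end{lemma}

\begin{proof}
Let $d=(1+(\tau-\log T)^2)^{1/2}$, and put
\[
 Z=\log W-(p+1)F-bu-d,\qquad G=F+(bu+d)/p .
\]
For large $b$, the Aubin--Yau inequality and \eqref{eq:cscK} give
\[
 \Delta Z\geq W^{-1}\Delta_{\hat\omega}F+\tr\hat\omega-C_p\geq W^{-1}\Delta_{\hat\omega}G+\tr\hat\omega-C_p' .
\]
Here we used $W\geq c$.
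Multiply by $e^{pZ}$ and integrate against $\mu$.
Since $e^{pZ}W^{-1}\mu=e^{(p-1)Z-pG}\hat\omega^n$, we have
\[
 \begin{aligned}
 -\int_Xe^{pZ}\,\frac{\Delta_{\hat\omega}G}W\,d\mu
 &=\int_X\frac{e^{pZ}}W\big((p-1)\la\nabla Z,\nabla G\ra_{\hat\omega}-p|\nabla G|_{\hat\omega}^2\big)d\mu\\
 &\leq p\int_Xe^{pZ}|\nabla Z|^2_{\omega_\varphi}\,d\mu=-\int_Xe^{pZ}\Delta Z\,d\mu .
 \end{aligned}
\]
It follows that $\int e^{pZ}\tr\hat\omega\,d\mu\leq C_p'\int e^{pZ}d\mu$.
As $\tr\hat\omega\geq cW^{1/(n-1)}$, the region where $W$ is large can be absorbed.
We obtain $\int e^{pZ}d\mu\leq C_p\int e^{-pd}\hat\omega^n\leq C_p/T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We have $\sigma>0$ by Proposition~\ref{prop:convex}.
Proposition~\ref{prop:C0} and Lemma~\ref{lem:W2p} bound $\omega_\varphi$ and its inverse in every $L^p$, uniformly in all charts.
For a cscK metric on a ball, such bounds with $p$ large imply interior bounds for the metric, its inverse, and all its derivatives.
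This is the interior estimate of \cite{CC1}.

Thus $u$ is bounded in $C^k(\hat\omega)$ for every $k$, and $\omega_\varphi\geq c\,\hat\omega$, uniformly in $\beta$.
As $\beta\to0$, we have $\tau\to\log t$ in $C^\infty_{\rm loc}(X\setminus D)$.
A subsequence of the potentials therefore converges to $-a\log t+u_\infty$, where $u_\infty$ is bounded with all its derivatives for the metric $\omega_0-a\,\ddc\log t$.
The limit metric is of Poincar\'e type and has scalar curvature $\overline S$.
\end{proof}

\section{Coercivity and applications}\label{sec:converse}

\subsection{Proof of Theorem~\ref{thm:B}}
One implication is Theorem~\ref{thm:A}.
For the other, let $\omega_P=\omega_0+\ddc\varphi_P$ be a cscK metric of Poincar\'e type.
Proposition~\ref{prop:end} will give compactness of bounded minimizing sequences.
We identify their limit by a perturbation argument, as in \cite{BB,BDL20,Yao}.

By \cite{AuTop,AuAsym}, $\sigma>0$ and $\alpha|_D$ contains a cscK metric.
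Moreover,
\[
 \varphi_P=-a\log t+\phi+O(t^{-\eta})
\]
with all derivatives, for some $\eta>0$, where $\phi$ is smooth on $X$ and restricts to the cscK potential on $D$.
By \cite{BDL20}, $\MM_D$ is coercive.

We also use Sektnan's linear theory \cite{Sek}.
Under our assumption on vector fields, for every $h\in C_c^\infty(X\setminus D)$ with $\int h\,\omega_P^n=0$, the Lichnerowicz equation $\mathcal D^*\mathcal Db=-h$ has a solution.
After decreasing $\eta$, this solution is $O(t^{-\eta})$ with all derivatives.
For such $h>-1$, put
\[
 \FF(w)=\int_Xw\,(1+h)\,\omega_P^n-E(w).
\]

\begin{lemma}\label{lem:slope}
Let $w$ be a bounded $\omega_0$-psh function whose Monge--Amp\`ere measure has bounded density.
For small $s\geq0$,
\[
 \MM(w)+s\FF(w)\geq\MM(\varphi_P)+s\FF(\varphi_P)-C_hs^2\|w\| .
\]
\end{lemma}

\begin{proof}
At $\varphi_P+sb$, the first variation of $\MM+s\FF$ has density $O(s^2)$ with respect to the volume form.
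The value of the functional there differs from its value at $\varphi_P$ by $O(s^2)$.

Define orbifold K\"ahler potentials $\varphi_{\beta,s}$ from $\varphi_P+sb$ by replacing $\log t$ by $\tau$ and cutting off the decaying terms where $t$ is comparable to $\beta^{-1/2}$.
Let $\FF_\beta$ be obtained from $\FF$ by replacing $(1+h)\omega_P^n$ by $\MA(\varphi_{\beta,0})+h\omega_P^n$.
For small $\beta$ this measure is positive, so $\FF_\beta$ is convex along weak geodesics.

On $\{t\leq C\beta^{-1/2}\}$, the two metrics differ by $o(1)$ with all derivatives as $\beta\to0$.
Beyond this region, the new metric approaches the product of the cscK metric on $D$ and a hyperbolic cone, whose scalar curvature is $\overline S$.
The first variation of $\MM_\beta+s\FF_\beta$ at $\varphi_{\beta,s}$ thus has density $O(s^2)+o(1)$.
Convexity and the slope inequality of \cite{BB} give
\[
 (\MM_\beta+s\FF_\beta)(w)\geq(\MM_\beta+s\FF_\beta)(\varphi_{\beta,s})-(C_hs^2+o(1))\,d_1(w,\varphi_{\beta,s}).
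\]

The potentials $\varphi_{\beta,s}$ converge to $\varphi_P+sb$ in $d_1$.
Their entropies converge as well, since $\{t\geq T\}$ contributes $O(T^{-1}\log T)$ uniformly.
Letting $\beta\to0$ proves the lemma.
\end{proof}

Taking $s=0$ shows that $\MM\geq M_*:=\MM(\varphi_P)$.
Suppose that $\MM$ is not coercive, and normalize all potentials by $E=E(\varphi_P)$.
There are smooth K\"ahler potentials $\phi_j$ with $d_j=d_1(\phi_j,\varphi_P)\to\infty$ and $\MM(\phi_j)=o(d_j)$.

Choose $\beta_j\to0$ sufficiently fast, and take the point at distance one from $\varphi_{\beta_j,0}$ on the geodesic to $\phi_j$.
Convexity of $\MM_{\beta_j}$, smooth approximation, and \eqref{eq:angle} give smooth K\"ahler potentials $u_j$ with
\begin{equation}\label{eq:minimizing}
 d_1(u_j,\varphi_P)\to1,\qquad \MM(u_j)\to M_* .
\end{equation}

We claim that this sequence is relatively compact for $d_1$.
Let $\psi_x^j$ and $\gamma_y^j$ be the envelopes of $u_j$ and their restrictions.
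Lemmas~\ref{lem:average} and~\ref{lem:slope} give $\MM_{0,x}(\psi_x^j)\geq M_*-Cx^{\kappa'}$.
Let $\beta\to0$ in Proposition~\ref{prop:end}, and use \eqref{eq:coarse} and $Y_-\leq C|\log y|$.
We obtain
\[
 \limsup_{j\to\infty}\int_0^x\|\gamma_y^j\|\,dy\leq C\varepsilon+Cx^{\kappa'}+C_\varepsilon x|\log x|,\qquad x\leq x_\varepsilon .
\]
The left-hand side therefore tends to zero with $x$.

Since $\psi_x^j\geq u_j$ on the support of $\MA(\psi_x^j)$, by (E2) and \eqref{eq:energy} we have
\[
 I(u_j,\widetilde\psi_x^j)\leq C\big(E(\psi_x^j)-E(u_j)+Cx\big)\leq C\int_0^x\|\gamma_y^j\|\,dy .
\]
For fixed $x$, Proposition~\ref{prop:end} bounds $\MM_{0,x}(\psi_x^j)$ from above, and \eqref{eq:restrict} bounds $\int t\,\MA(\psi_x^j)$.
The potentials $\psi_x^j$ thus have bounded entropy with respect to $dV$, and they form a relatively compact set by \cite{BBEGZ}.
On bounded sets of normalized potentials, $d_1$ is small when $I$ is small \cite{BJ}.
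Hence $(u_j)$ is totally bounded, which proves the claim.

Let $u_\infty$ be a limit point.
Apply Lemma~\ref{lem:slope} to $u_j$, let $j\to\infty$, divide by $s$, and let $s\to0$.
This gives
\[
 \int_X(u_\infty-\varphi_P)(1+h)\,\omega_P^n\geq0
\]
for every admissible $h$, so $u_\infty\geq\varphi_P$.
The two potentials have the same energy and therefore coincide.
This contradicts \eqref{eq:minimizing} and proves Theorem~\ref{thm:B}.\qed

\subsection{Proof of Corollary~\ref{cor:C}}
The divisor is connected because it is ample.
Choose $\omega_0\in c_1(\mathcal L)$ and $\Theta=k\omega_0$, so that $\theta=\Ric(dV)-k\omega_0$.
On both $X$ and $D$, we have $\RE_{-\omega_0}=I(\cdot,0)-J\geq J/n$.
Integration by parts gives $\RE_{\Ric(dV)}\geq-C_1J-C$, where $C_1$ depends only on $(X,\omega_0,dV)$.

The entropy on $D$ is bounded below.
On $X$, comparison with the finite measure $t^{-2}e^tdV$ and (E3) give
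\[
 \Ent(\MA(w)|\mu_0)\geq-C-2\int_X\log t\;\MA(w)\geq-J(w)-C' .
\]
Both functionals are thus coercive when $k>n(C_1+1)$, and Theorem~\ref{thm:A} applies.\qed

\end{document}
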